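\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\allowdisplaybreaks

\title{Self-Induced Separation and Non-Uniqueness\\ for the Stationary Triple-Deck Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct nontrivial global solutions of the homogeneous stationary Triple-Deck equations on a flat wall. The base flow is a Couette--Poiseuille flow with an adverse pressure gradient and small wall shear. For the supersonic interaction law the solution leaves the attached flow without any forcing, crosses a separation point with no Goldstein singularity, and converges to a reversed flow. For the subsonic law a reversed flow reattaches in the same way, and there are small bumps over which the equations have arbitrarily many solutions. These results follow from a rigorous justification of the marginal separation equation in this setting. The main tool is a multiplier whose coercivity does not depend on the sign of the velocity.
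\end{abstract}

\section{Introduction}

In coordinates attached to the wall, the stationary Triple-Deck equations for the velocity $[U,V]$ and the pressure $P=P(x)$ are
\begin{subequations}\label{TD}
\begin{align}
&U\p_xU+V\p_yU-\p_y^2U+\p_xP=0,\qquad \p_xU+\p_yV=0,\qquad (x,y)\in\R\times\R_+,\\
&[U,V]|_{y=0}=0,\qquad x\in\R .
\end{align}
\end{subequations}
Their parallel solutions are the Couette--Poiseuille flows, for which $\p_xP$ is constant. We consider an adverse gradient and normalize it to $1$. For $\tau>0$ set
\[
U_+=\tfrac12y^2+\tau y,\qquad U_-=\tfrac12y^2-\tau y .
\]
The flow $U_+$ is attached, and $U_-$ is reversed in $0<y<2\tau$. The usual matching condition requires $U$ to be, for large $y$, a vertical translate of the base profile:
\begin{equation}\label{far}
\lim_{y\to\infty}\Big(U-\tfrac12\big(y+A(x)\big)^2+\tfrac12\tau^2\Big)=0 .
\end{equation}
The unknown displacement $A$ is coupled to the pressure by
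\begin{equation}\label{law}
P=x+\Lambda(A-F),\qquad \Lambda=|\p_x|\ \ \text{(subsonic)}\quad\text{or}\quad\Lambda=-\p_x\ \ \text{(supersonic)},
\end{equation}
where $F$ is the shape of the wall. When $F=0$ the problem is homogeneous, and $U_\pm$ are solutions with $A=\pm\tau$.

\subsection{Overview of free interaction and separation}

When the pressure is prescribed, \eqref{TD} is the Prandtl system. Goldstein \cite{Go} predicted that its solutions end in a square-root singularity where the wall shear vanishes. Rigorous results on separation are due, among others, to Dalibard and Masmoudi \cite{DM}, Shen, Wang and Zhang \cite{SWZ}, and Duong, Ghoul, Iyer and Maekawa \cite{DGIM}. Reversed flow makes the equation forward--backward parabolic. It has been treated on bounded $x$-intervals by Iyer and Masmoudi \cite{IMas} and by Dalibard, Marbach and Rax \cite{DMR}.

Triple-Deck theory rests on the expectation that the interaction \eqref{law} removes the singularity. Catherall and Mangler \cite{CM} observed numerically that prescribing the displacement does so. Stewartson and Williams \cite{SW} and Neiland \cite{Ne}, building on Lighthill \cite{Li}, argued that a supersonic boundary layer on a flat wall can even separate with no forcing at all. This is called \emph{self-induced separation}.

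Since the system is homogeneous, Meyer \cite{Me} asked whether it has nontrivial solutions, perhaps only for special values of a hidden parameter. The mathematical results we know of point towards rigidity. For the subsonic law and the Couette flow $U=y$, Iyer and Maekawa \cite{IM} proved that there is no other solution in a scale invariant neighborhood, and remarked that no mechanism generating nontrivial solutions is apparent. Dong, Wang, Wu and Zhang \cite{DWWZ} proved existence and local uniqueness over small roughness, with the lower deck truncated at a large height. In both works the flow stays attached.

Here we exhibit such a mechanism, in the regime where the incoming layer is close to separation. The Triple-Deck problem with a parabolic profile goes back to Stewartson \cite{St}; see also \cite{ES}. For small wall shear it reduces formally to the marginal separation equation of Ruban \cite{Ru} and Stewartson, Smith and Kaups \cite{SSK}. Multiple solutions and long bubbles for that equation were found by numerical and asymptotic methods in \cite{Ru,SSK,BS}. We claim no novelty for the formal reduction.

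\subsection{Main results}

Fix an integer $l\ge2$. By a \emph{solution} we mean $[U,V,P,A]$ of class $C^l$ up to the wall that satisfies \eqref{TD}--\eqref{law}. Limits of $U$ as $x\to\pm\infty$ are locally uniform in $y$. The \emph{wall shear} is $\p_yU(x,0)$.

\begin{theorem}[Self-induced separation and reattachment]\label{thm1}
Let $F=0$. For every sufficiently small $\tau>0$ there is a solution on $\R\times\R_+$ with $\frac12\le\p_y^2U\le\frac32$ and the following properties.

\noindent{\rm(i)} For the supersonic law, $U\to U_+$ as $x\to-\infty$ and $U\to U_-$ as $x\to+\infty$. The wall shear goes from $\tau$ to $-\tau$, and its first zero is simple.

\noindent{\rm(ii)} For the subsonic law, $U\to U_-$ as $x\to-\infty$ and $U\to U_+$ as $x\to+\infty$. The wall shear goes from $-\tau$ to $\tau$, and its last zero is simple.
\end{theorem}

Thus, for Couette--Poiseuille base flows, Meyer's question has a positive answer under both laws and for a whole interval of parameters. To our knowledge these are the first rigorous global solutions of the homogeneous equations that pass through a point of zero wall shear.

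Uniqueness fails even when the same attached state is imposed at both ends. Put
\[
\Theta(z)=\sqrt z\,K_{1/4}\big(z^2/\sqrt8\big),\qquad \kappa=\frac{\Theta(0)}{2\int_0^\infty z\Theta\,dz}>0,\qquad X=(\kappa\tau)^{2/3}x,
\]
where $K_{1/4}$ is the modified Bessel function.

\begin{theorem}[Non-uniqueness]\label{thm2}
Consider the subsonic law. For every $k\ge1$ there is $f\in C_c^\infty(\R)$ such that, for all sufficiently small $\tau>0$, the wall $F=\tau f(X)$ carries at least $2^k$ solutions with $U\to U_+$ as $x\to\pm\infty$. One of them has $U>0$ for all $y>0$. Each of the others has a bounded nonempty region of reversed flow.
\end{theorem}

Both theorems follow from a third. Let $\p_\pm^\gamma$ be the Fourier multiplier with symbol $(\pm i\xi)^\gamma$, and set $\cA=-\p_+^{1/2}\Lambda$. Then $\cA=\p_+^{3/2}$ for the supersonic law and $\cA=\p_-^{3/2}$ for the subsonic law. The marginal separation equation is
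\begin{equation}\label{model}
\cA(B-f)=B^2-1 .
\end{equation}
We call a solution $B_0$ of \eqref{model} \emph{regular} if the following two conditions hold.
\begin{itemize}
\item $B_0-S\in H^\infty(\R)$ for a smooth function $S$ that equals $1$ or $-1$ near each of $\pm\infty$.
\item The linearization $\cL=\cA-2B_0:H^{3/2}(\R)\to L^2(\R)$ is onto.
\end{itemize}

\begin{theorem}\label{thm3}
Let $f\in C_c^\infty(\R)$, and let $B_0$ be a regular solution of \eqref{model}. For all sufficiently small $\tau>0$ there is a solution over the wall $F=\tau f(X)$ such that
\[
\|\tau^{-1}A-B_0\|_{C^1_X}+\|\tau^{-1}\p_yU|_{y=0}-B_0\|_{C^1_X}\le C\tau^{7/6},\qquad |\p_y^2U-1|\le C\tau^{7/3}.
\]
As $x\to\pm\infty$, $U\to\frac12y^2+\tau B_0(\pm\infty)y$ and the wall shear tends to $\tau B_0(\pm\infty)$.
\end{theorem}

\begin{remark}
The pure Couette flow corresponds formally to $\tau\to\infty$ and is not covered. We therefore settle neither the global rigidity problem posed in \cite{IM} nor the original problem of \cite{SW}. We also do not claim that the solutions in Theorem \ref{thm1} are unique, or that their wall shear vanishes only once.
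\end{remark}

The proof of Theorem \ref{thm3} depends on two observations.

\medskip
(1) \emph{A multiplier that ignores flow reversal.} The linearization at $\frac12y^2$ does not control the actual one. The term (wall shear)$\times y\p_x$ dominates near the wall at high frequency, and it changes sign at separation. If $\varphi$ is a perturbation of the stream function, we test the vorticity equation near the wall with
\[
\frac{U-y\,\p_yU|_{y=0}}{y\,\p_y^2U}\,\p_y^2\varphi-\frac{\varphi}{y}.
\]
This makes the transport part an exact derivative up to lower order terms, and the viscous part positive, for either sign of the wall shear. We never divide by $U$ where it may vanish, and we need not locate the curve $\{U=0\}$. The multiplier combines the quotient $\varphi/U$ of Guo and Iyer \cite{GI} with the weight $1/\p_y^2U$ used for convex or concave profiles in \cite{Br,MW,GVIM}.

\medskip
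(2) \emph{Slow tails.} The two end states carry different mass fluxes. Formally this produces a correction of size $|x|^{-1/4}$, which is not in $L^2$. We therefore measure low frequencies in $\dot H^{3/8}$. The growth of $V$ for large $y$ is removed by the change of variables of \cite{IM}, together with a correction of the unknown that respects these tails.

\medskip
Section \ref{sec.pre} contains the function spaces and the linear theory at $\frac12y^2$. Section \ref{sec.red} derives the reduced system and solves its linearization. Theorem \ref{thm3} is proved in Section \ref{sec.main}, and Theorems \ref{thm1} and \ref{thm2} in Section \ref{sec.model}.

\section{Preliminaries}\label{sec.pre}

We fix a regular solution $B_0$ and an integer $n\ge3$, large in terms of $l$. Constants in $\lesssim$ may depend on $n$ and $B_0$, but not on the parameters $\delta$ and $N$ introduced below. We also fix a smooth function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and put $\chi_0(z)=1-\chi(2z)$.

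\subsection{Function spaces}

For functions of $x$ write $|h|_n=\|h\|_{H^n}$ and $|h|_W=\|h\|_{L^\infty}+\|h'\|_{H^{n-1}}$. Then
\[
|ah|_n\lesssim|a|_W|h|_n,\qquad |ah|_W\lesssim|a|_W|h|_W .
\]
For $\sigma\ge1$ let $\cH^\sigma=\dot H^{3/8}\cap\dot H^\sigma$, realized inside $L^8$. This is an algebra of continuous functions vanishing at infinity. Multiplication by $\operatorname{sgn}x$ is bounded on $\dot H^{3/8}$, hence so is multiplication by its mollifications. It follows that multiplication by $B_0$ is bounded on $\cH^\sigma$.

\begin{lemma}\label{lem.inv}
$\cL$ has a bounded right inverse $\cL^{-1}:\cH^{n+1/2}\to\cH^{n+2}$.
\end{lemma}

\begin{proof}
A bounded right inverse $L^2\to H^{3/2}$ exists. By elliptic regularity it maps $H^{n+1/2}$ to $H^{n+2}$. Given $h\in\cH^{n+1/2}$, let $h_0$ be its part with frequencies $|\xi|\le1$, and put $v=-\frac12B_0h_0\in\cH^{n+2}$. Since $v'$ and $B_0^2-1$ lie in $H^\infty$,
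\[
h-\cL v=(h-h_0)-(B_0^2-1)h_0-\cA v\in H^{n+1/2}.
\]
Apply the first right inverse to this remainder.
\end{proof}

We shall first replace $\p_x$ by a bounded operator. For $N\ge1$ let
\[
Dh(x)=\int_\R\frac{h(x+t)-h(x)}{t}\,\frac N2e^{-N|t|}\,dt .
\]
Its symbol is $s(\xi)=iN\arctan(\xi/N)$. Hence $D$ is skew-adjoint and $\frac\pi4\min\{|\xi|,1\}\le|s|\le\min\{|\xi|,2N\}$. In particular $\|h'\|_{H^{n-1}}\lesssim|Dh|_n$. As $D$ is an average of difference quotients,
\begin{equation}\label{com1}
\|[D,a]h\|_{L^2}\le\min\big\{\|a'\|_{L^\infty}\|h\|_{L^2},\ \|a'\|_{L^2}\|h\|_{L^\infty}\big\}.
\end{equation}
Consequently
\begin{equation}\label{com2}
\|[T,a]h\|_{L^2}\lesssim|Da|_n|h|_W\qquad\text{for }T=D\p_x^j,\quad 0\le j\le n .
\end{equation}
To see this, expand $\p_x^j(ah)$. The term $ah^{(j)}$ contributes $[D,a]h^{(j)}$. For $j\ge1$ the term $a^{(j)}h$ contributes $hDa^{(j)}+[D,h]a^{(j)}$. For the remaining terms use $|s|\le|\xi|$.

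\subsection{The linear problem at the separation profile}

\begin{proposition}\label{prop.ode}
Let $s\in i\R\setminus\{0\}$. There is a linear map $(g,c_0,c_1)\mapsto(\phi,p)$, defined on $H^1(\R_+)\times\mathbb C^2$ and with $p\in\mathbb C$, such that
\begin{equation}\label{ode}
s\big(\tfrac12z^2\phi'-z\phi\big)-\phi'''+p=g,\qquad\phi(0)=c_0,\quad\phi'(0)=c_1 .
\end{equation}
With norms in $L^2(\R_+)$, it satisfies
\begin{align}
\|\phi'''\|+|s|^{\frac14}\|\phi''\|+|s|^{\frac12}\|\phi'\|&\lesssim\|g\|+|s|^{\frac58}|c_0|+|s|^{\frac38}|c_1|,\label{ode1}\\
\|\phi''''\|+|s|\big(\|z^2\phi''\|+\|z\phi'\|+\|\phi\|\big)&\lesssim\|g'\|+|s|^{\frac78}|c_0|+|s|^{\frac58}|c_1|,\label{ode2}\\
|p-2\kappa s^{\frac12}c_1|&\lesssim|s|^{\frac34}|c_0|+\min\{|s|^{\frac18},1\}\|g\|_{H^1}.\label{ode3}
\end{align}
\end{proposition}

\begin{proof}
In terms of $\Psi=\frac z2\phi'-\phi$, problem \eqref{ode} reads
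\[
\Psi''-\tfrac s2z^2\Psi=\tfrac z2(p-g),\qquad\Psi(0)=-c_0,\quad\Psi'(0)=-\tfrac12c_1 .
\]
The function $\Theta$ is entire, solves $\Theta''=\frac12z^2\Theta$, and decays rapidly in $|\arg z|<\pi/4$. Pairing with $\Theta_s(z)=\Theta(s^{1/4}z)$ and rotating the contour shows that $p$ must be given by
\begin{equation}\label{pform}
p\,s^{-\frac12}\int_0^\infty z\Theta\,dz=c_1\Theta(0)-2c_0s^{\frac14}\Theta'(0)+\int_0^\infty zg\Theta_s\,dz .
\end{equation}
We define $p$ in this way, and \eqref{ode3} follows. The remaining assertions are invariant under scaling, so let $|s|=1$. After subtracting $(c_0+c_1z)\chi_0$ we may assume $c_0=c_1=0$. Then $|p|\lesssim\|g\|$.

Write $\Psi=-p\chi/(sz)+\Psi_1$. Then $\Psi_1''-\frac s2z^2\Psi_1=zh$ with $\|h\|\lesssim\|g\|$. The Lax--Milgram theorem gives a solution with $\Psi_1(0)=0$ and $\|\Psi_1'\|+\|z\Psi_1\|\lesssim\|g\|$. Hence $\|\Psi''/z\|\lesssim\|g\|$. By \eqref{pform} we have $\Psi'(0)=0$, so $\Psi=O(z^3)$ near $0$. Put $\phi(z)=-2\int_1^\infty\Psi(zt)t^{-3}dt$. This solves \eqref{ode}, the functions $\phi,z\phi',z\phi''$ lie in $L^2$, and $\|\phi'''\|=2\|\Psi''/z\|\lesssim\|g\|$.

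Testing \eqref{ode} with $\bar\phi'$ gives
\[
s\Big(\tfrac12\|z\phi'\|^2+\tfrac12\|\phi\|^2-i\operatorname{Im}\int z\phi\bar\phi'\Big)+\|\phi''\|^2=\int g\bar\phi'=-\int g'\bar\phi .
\]
Take first the imaginary and then the real part. Since $\|\phi'\|\lesssim\|z\phi'\|+\|\phi''\|$, we obtain
\[
\|\phi\|+\|z\phi'\|+\|\phi'\|+\|\phi''\|\lesssim\min\{\|g\|,\|g'\|\}.
\]
This proves \eqref{ode1}. Finally, $w=\phi''$ solves $w''-\frac s2z^2w=-g'-s\phi$, so $\|w\|_{H^2(0,2)}\lesssim\|g'\|$. Test the equation for $\chi w$ with $\min\{z,R\}^2\chi\bar w$, add real and imaginary parts, and let $R\to\infty$. This gives $\|z^2w\|\lesssim\|g'\|$, and \eqref{ode2} follows.
\end{proof}

For functions of $(x,z)$ we now write $\|\cdot\|$, $\|\cdot\|_I$ and $\|\cdot\|_{H^j}$ for the norms of $L^2(\R_+;H^n_x)$, $L^2(I;H^n_x)$ and $H^j(\R_+;H^n_x)$. Let $\cY$ be the Hilbert space of real triples, with $c_0$ taken modulo constants, whose norm is equivalent to
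\[
\|(g,c_0,c_1)\|_\cY=\|g\|_{H^1}+\|c_0\|_{\dot H^{5/8}}+\|c_1\|_{\dot H^{3/8}}+|Dc_0|_n+|Dc_1|_n .
\]
Applying Proposition \ref{prop.ode} at each frequency, with $s=s(\xi)$, we associate to each triple a solution $(\phi,p)$ of
\begin{equation}\label{flat}
\big(\tfrac12z^2\p_z-z\big)D\phi-\phi_{zzz}+p=g,\qquad\phi|_{z=0}=c_0,\quad\phi_z|_{z=0}=c_1 .
\end{equation}
We identify $\phi$ with its data, and write $\phi\in\cY$ and $\|\phi\|_\cY$.

Let $M(\xi)$ be the sum of the right sides of \eqref{ode1} and \eqref{ode2}, so that $\|\langle\xi\rangle^nM\|_{L^2}\lesssim\|\phi\|_\cY$. Those estimates give
\[
|\hat\phi_{zz}|\lesssim|s|^{-\frac18}M,\qquad|\hat\phi_z|\lesssim\min\{|s|^{-\frac38},|s|^{-1}z^{-\frac32}\}M\le|s|^{-\frac7{16}}z^{-\frac3{20}}M .
\]
Therefore
\begin{gather}
\|\phi_{zzz}\|_{H^1}+\|z^2D\phi_{zz}\|+\|zD\phi_z\|+\|D\phi\|\lesssim\|\phi\|_\cY,\label{Y1}\\
\sup_z\Big(\|\phi_z\|_{\cH^n}+\|\phi_{zz}\|_{\dot H^{1/8}\cap\dot H^n}+z^{\frac3{20}}\|\phi_z\|_{L^\infty_x}\Big)\lesssim\|\phi\|_\cY.\label{Y2}
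\end{gather}
In particular $|\phi_z|_W+|\phi_{zz}|_W\lesssim\|\phi\|_\cY$ for every $z$. Similarly, \eqref{ode3} gives
\begin{equation}\label{Y3}
\|p-2\kappa D^{\frac12}c_1\|_{\dot H^{-1/8}\cap H^n}\lesssim\|(g,c_0,0)\|_\cY,\qquad\|D^{\frac12}c_1\|_{\dot H^{-1/8}\cap H^n}\lesssim\|(0,0,c_1)\|_\cY .
\end{equation}

Estimate \eqref{Y1} degenerates at the wall, so we also use the norm
\[
\|\phi\|_*=\|\phi\|_\cY+\|\sqrt z\,D\phi_{zzz}\|_{(0,3)} .
\]
For fixed $N$ it is equivalent to $\|\phi\|_\cY$. By Hardy's inequality, uniformly in $N$,
\begin{equation}\label{Y4}
\|D\phi\|_{H^2}\lesssim\|\phi\|_* .
\end{equation}

\section{Reduction system}\label{sec.red}

Let $\ell=(\kappa\tau)^{-1/6}$ and $\delta=\tau/\ell=\kappa^{1/6}\tau^{7/6}$. Divide $x,y,U,V,P,A$ by $\ell^4,\ell,\ell^2,\ell^{-1},\ell^4,\ell$, respectively. The new horizontal variable is $X$, which we call $x$ again. Equations \eqref{TD} are unchanged, and $\tau$ is replaced by $\delta$ in \eqref{far}. With $A=\delta B$, the law \eqref{law} becomes
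\begin{equation}\label{law2}
\p_xP=1+\delta^2p,\qquad p=\kappa\,\p_x\Lambda(B-f).
\end{equation}

As in \cite{IM}, we absorb the displacement away from the wall by a new coordinate $z$:
\[
y=z-\delta B\chi(z),\qquad J=1-\delta B\chi'(z),\qquad Y=y+\delta B=z+\delta B(1-\chi).
\]
From now on $\p_x$ is taken at fixed $z$, and $\p_y=J^{-1}\p_z$. Let $\psi$ be the stream function, $U=\p_y\psi$ and $\omega=\p_yU$. The Jacobian $U\p_xU-\omega\p_x\psi$ is the same whether $\p_x$ is taken at fixed $y$ or at fixed $z$. We write
\[
\psi=\tfrac16Y^3-\tfrac12\delta^2Y+\delta^2\Phi,\qquad u=\p_y\Phi,\qquad w=\p_y^2\Phi .
\]
We have $\p_xY=\delta B'(1-\chi)$ and $\p_xu=\p_y\p_x\Phi+\delta B'\chi'J^{-1}u$. Hence \eqref{TD} is equivalent to
\begin{equation}\label{red}
(U\p_y-\omega)\p_x\Phi-\p_y^3\Phi+p=g,\qquad\Phi|_{z=0}=c_0,\quad\Phi_z|_{z=0}=c_1,
\end{equation}
where
\begin{equation}\label{data}
\begin{gathered}
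g=-\delta B'\Big\{(1-\chi)\big(Yu-\tfrac12(Y^2-\delta^2)w\big)+\chi'J^{-1}Uu\Big\},\\
c_0=\tfrac\delta6(3B-B^3),\qquad c_1=\tfrac12(1-B^2).
\end{gathered}
\end{equation}
Note that $g$ is supported in $z\le2$. Condition \eqref{far} says that $u\to0$ as $z\to\infty$.

\subsection{The linearized problem}

Let $B=B_0+b$ and $\tilde\phi\in\cY$, with
\begin{equation}\label{hyp}
\|b\|_{\cH^{n+2}}\le1,\qquad\delta\|\tilde\phi\|_*\le1,
\end{equation}
and let $\delta$ be small. Define the coefficients
\begin{equation}\label{coef}
\omega=Y+\delta^2\tilde\phi_{zz},\qquad U=\int_0^z\omega J\,dz=\tfrac12(Y^2-\delta^2B^2)+\delta^2\int_0^zJ\tilde\phi_{zz}\,dz,\qquad q=\p_y\omega .
\end{equation}
By \eqref{com2}, \eqref{Y1}, \eqref{Y2} and \eqref{Y4}, uniformly in $z$,
\begin{equation}\label{coef2}
\begin{gathered}
|U-\tfrac12z^2|_W\lesssim\delta\min\{z,1\},\qquad|\omega-z|_W+|q-1|_W+|DU|_n\lesssim\delta,\\
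\|\p_zq\|+\|D\omega\|\lesssim\delta .
\end{gathered}
\end{equation}

The functions $\phi_z$ and $\phi_{zz}$ need not be in $L^2_x$, so $(\p_y^3-\p_z^3)\phi$ is not an admissible source. We therefore look for $\Phi$ in the form $\Phi=\phi+E$ with $\phi\in\cY$, where $E=0$ for $z\ge2$ and
\[
E_z=-\delta B\Big((1+J)\chi'\phi_z+J\int_z^\infty\chi''\phi_z\,dz\Big).
\]
This choice gives $\p_y\Phi=\phi_z+\delta B\int_z^\infty\chi'\phi_{zz}\,dz$, and hence
\[
\p_y^2\Phi=\phi_{zz},\qquad\p_y^3\Phi=J^{-1}\phi_{zzz}.
\]
The correction $E$ depends only on $\phi_z$ for $1\le z\le2$. Multiplication by $B$ is bounded on $\cH^1$. Thus \eqref{com2}, \eqref{Y1} and \eqref{Y2} give
\begin{equation}\label{E}
\|DE\|_{H^2}+\big\|(0,E|_{z=0},E_z|_{z=0})\big\|_\cY\lesssim\delta\|\phi\|_\cY .
\end{equation}
The linearized problem is to find $\phi\in\cY$, with its associated $p$, such that
\begin{equation}\label{lin}
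(U\p_y-\omega)D\Phi-\p_y^3\Phi+p=g,\qquad\Phi|_{z=0}=c_0,\quad\Phi_z|_{z=0}=c_1 .
\end{equation}

\subsection{An estimate across flow reversal}

Let $\zeta=\zeta(z)$ be smooth and nonincreasing, with $\zeta=1$ on $[0,3]$, $\zeta=0$ on $[4,\infty)$ and $|\zeta'|\lesssim\sqrt\zeta$.

\begin{lemma}\label{lem.key}
Let $\varphi\in L^2_xH^4_z$ be real, with $z\varphi_z,z^2\varphi_{zz}\in L^2$ and $\varphi=\varphi_z=0$ at $z=0$. Suppose that
\[
(U\p_y-\omega)D\varphi-\p_y^3\varphi+\pi(x)=G
\]
with $\pi\in L^2(\R)$ and $G\in L^2(\R\times\R_+)$. Then $\cT=\|\sqrt{\zeta y}\,\p_y^3\varphi\|_{L^2}$ satisfies
\[
\cT^2\lesssim\|\varphi\|_{L^2_xH^2_z(3,4)}^2+\delta\|\varphi\|_{L^2_xH^2_z}^2+\|G\|_{L^2}^2+\|G\|_{L^2}\|\varphi\|_{L^2_xH^2_z}.
\]
\end{lemma}

\begin{proof}
In this proof primes denote $\p_y$, and integrals are in $y$ at fixed $x$. Let $\omega_0=\omega|_{z=0}$, so that $|\omega_0|_W\lesssim\delta$. Put
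\[
m=\alpha\varphi''-\beta\varphi,\qquad\alpha=\zeta\,\frac{U-\omega_0y}{yq},\qquad\beta=\frac\zeta y+(1-\zeta)\frac{\omega_0}U .
\]
We divide by $U$ only for $z\ge3$, where $U$ is comparable to $z^2$. The coefficients satisfy
\begin{equation}\label{alg}
U\beta=\alpha q+\omega_0 .
\end{equation}
Multiply the equation by $-m'$. Since $m$ vanishes at $0$ and at $\infty$, the term $\pi$ drops out. Using $(Uh'-\omega h)'=Uh''-qh$ and \eqref{alg}, we obtain
\begin{equation}\label{ident}
\mathcal S(D\varphi,\varphi)+\int\varphi'''m'=-\int Gm',
\end{equation}
where
\[
\mathcal S(h,\varphi)=\int\alpha Uh''\varphi''-\alpha q(h''\varphi+h\varphi'')+q\beta h\varphi+\omega_0h'\varphi' .
\]

\emph{The transport term.} The form $\mathcal S$ is symmetric. Write it in terms of $z$-derivatives and $dz$. By \eqref{coef2}, the $x$-derivatives of its coefficients are $O(\delta)$, except for that of $h\varphi$, which is $O(\delta(1+z^{-1}))$. As $D$ is skew-adjoint, the integral of $\mathcal S(D\varphi,\varphi)$ in $x$ is a sum of commutators of $D$ with these coefficients. By \eqref{com1} and Hardy's inequality,
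\begin{equation}\label{transp}
\Big|\int_\R\mathcal S(D\varphi,\varphi)\,dx\Big|\lesssim\delta\|\varphi\|_{L^2_xH^2_z}^2 .
\end{equation}
No sign of $\mathcal S$ is needed.

\emph{The viscous term.} By Taylor's formula, $\alpha=\zeta y(\frac12+\epsilon)$ with
\[
\epsilon(y)=\frac1{q(y)}\int_0^1(1-t)q(ty)\,dt-\frac12 .
\]
We have $\epsilon(0)=0$ and $\|\epsilon'\|_{L^2_y}\lesssim\|q'\|_{L^2_y}\lesssim\delta$, uniformly in $x$. Hence $|\epsilon|\lesssim\delta\sqrt y$. Split
\[
m=\zeta m_0+\zeta y\epsilon\varphi''-(1-\zeta)\omega_0\frac\varphi U,\qquad m_0=\frac y2\varphi''-\frac\varphi y .
\]
With $\theta=\varphi/y$ we have $m_0'=\frac y2(\varphi'''+\theta'')$ and $\varphi'''=y\theta'''+3\theta''$. Therefore
\begin{equation}\label{pos}
\int\zeta\varphi'''m_0'=\frac12\int\zeta y(\varphi''')^2+\int\zeta y(\theta'')^2-\frac14\int\zeta'y^2(\theta'')^2\ \ge\ \frac12\,t^2,
\end{equation}
where $t=t(x)=\|\sqrt{\zeta y}\,\varphi'''\|_{L^2_y}$. The other contributions to $\int\varphi'''m'$ are bounded as follows:
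\begin{align*}
\Big|\int\zeta'\varphi'''m_0\Big|&\lesssim t\,\|\varphi\|_{H^2_z(3,4)},\\
\Big|\int\varphi'''(\zeta y\epsilon\varphi'')'\Big|&\lesssim\delta t\big(t+\|\varphi''\|_{L^2_y}+\|\sqrt{\zeta y}\,\varphi''\|_{L^\infty_y}\big)\lesssim\delta t\big(t+\|\varphi\|_{H^2_z}\big),\\
\Big|\int\varphi'''\big((1-\zeta)\omega_0\varphi/U\big)'\Big|&=\Big|\int\varphi''\big((1-\zeta)\omega_0\varphi/U\big)''\Big|\lesssim\delta\|\varphi\|_{H^2_z}^2 .
\end{align*}
In the second line we integrated $(\zeta y(\varphi'')^2)'$ to bound the $L^\infty$ norm. The same splitting, with $y\theta''=\varphi''-2\theta'$ and $\|\theta'\|_{L^2_y}\lesssim\|\varphi''\|_{L^2_y}$, gives $\|m'\|_{L^2_y}\lesssim t+\|\varphi\|_{H^2_z}$. Now integrate \eqref{ident} in $x$, and use \eqref{transp}, \eqref{pos} and Young's inequality.
\end{proof}

\subsection{Solvability of the linearized problem}

\begin{proposition}\label{prop.lin}
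Assume \eqref{hyp}, and let $\delta$ be sufficiently small, independently of $N$. For each $(g,c_0,c_1)\in\cY$, problem \eqref{lin} has a unique solution $\phi\in\cY$. With
\[
\cN=\|(g,c_0,c_1)\|_\cY+\|Dg\|+|D^2c_0|_n+|D^2c_1|_n,
\]
it satisfies
\begin{equation}\label{linest}
\|\phi\|_*\lesssim\cN,\qquad\|p-2\kappa D^{\frac12}c_1\|_{\dot H^{-1/8}\cap H^n}\lesssim\|(g,c_0,0)\|_\cY+\delta\cN .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: comparison with \eqref{flat}.} Problem \eqref{lin} says exactly that the data of $\phi$ are
\begin{equation}\label{dataeq}
\big(g-\mathcal R\phi,\ c_0-E|_{z=0},\ c_1-E_z|_{z=0}\big),
\end{equation}
where
\[
\mathcal R\phi=(U\p_y-\omega)D\Phi-\big(\tfrac12z^2\p_z-z\big)D\phi-(J^{-1}-1)\phi_{zzz}.
\]
The $z$-derivative of the first two terms is $J(U\p_y^2-q)D\Phi-(\frac12z^2\p_z^2-1)D\phi$. By \eqref{coef2}, \eqref{E}, \eqref{Y1} and \eqref{Y4},
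\begin{equation}\label{R}
\|\mathcal R\phi\|_{H^1}\lesssim\delta\big(\|\phi\|_\cY+\|zD\phi_{zz}\|_{(0,1)}\big)\lesssim\delta\|\phi\|_* .
\end{equation}
Hence every solution satisfies
\begin{equation}\label{low}
\|\phi\|_\cY\lesssim\cN+\delta\|\phi\|_* .
\end{equation}

\emph{Step 2: the estimate at the wall.} Let $T=D\p_x^j$ with $0\le j\le n$, and put
\[
\varphi=T\Phi-(Tc_0+zTc_1)\chi_0 .
\]
Since $D$ is bounded, $\varphi$ has the regularity required in Lemma \ref{lem.key}. It solves the equation there with $\pi=Tp$ and
\begin{align*}
G={}&Tg-[T,UJ^{-1}]D\Phi_z+[T,\omega]D\Phi+[T,\p_y^3]\Phi\\
&-\big((U\p_y-\omega)D-\p_y^3\big)\big((Tc_0+zTc_1)\chi_0\big).
\end{align*}
We apply \eqref{com2} for each $z$. The first two commutators are bounded in $L^2$ by
\[
\sup_z|D(UJ^{-1})|_n\,\|D\Phi_z\|+\|D\omega\|\,\sup_z|D\Phi|_n\lesssim\delta\|\phi\|_* .
\]
The third is supported in $1\le z\le2$. It involves only $\Phi_z,\Phi_{zz},\Phi_{zzz}$, whose $W$-norms are square integrable there, and it is $O(\delta\|\phi\|_\cY)$. Thus
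\[
\|G\|_{L^2}\lesssim\cN+\delta\|\phi\|_*,\qquad\|\varphi\|_{L^2_xH^2_z}\lesssim\cN+\|\phi\|_*,\qquad\|\varphi\|_{L^2_xH^2_z(3,4)}\lesssim\|\phi\|_\cY .
\]
In the same way, $T\phi_{zzz}=T(J\p_y^3\Phi)$ differs from $J\p_y^3\varphi$ by $O(\cN+\delta\|\phi\|_\cY)$ in $L^2$. Summing Lemma \ref{lem.key} over $j$ and using \eqref{low}, we find
\[
\|\phi\|_*^2\lesssim\cN^2+\cN\|\phi\|_*+\delta\|\phi\|_*^2 .
\]
This proves the first bound in \eqref{linest}. The second follows from \eqref{Y3} applied to the data \eqref{dataeq}, together with \eqref{E} and \eqref{R}.

\emph{Step 3: existence.} Fix $N$, and replace $\delta$ by $\lambda\delta$ in the coefficients, for $0\le\lambda\le1$. Problem \eqref{lin} is then given by a norm-continuous family of bounded operators on $\cY$, equal to the identity at $\lambda=0$. We have $\cN\le C_N\|(g,c_0,c_1)\|_\cY$, so Step 2 bounds these operators from below, uniformly in $\lambda$. The method of continuity shows that all of them are invertible.
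\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec.main}

\emph{The regularized problem.} Fix $N$, and consider the convex, weakly compact set
\[
\mathcal K=\big\{(b,\tilde\phi)\in\cH^{n+2}\times\cY:\ \|b\|_{\cH^{n+2}}\le C_1\delta,\ \|\tilde\phi\|_*\le C_0\big\}.
\]
We choose $C_0$, then $C_1$, and then $\delta$ so small that \eqref{hyp} holds on $\mathcal K$. Given $(b,\tilde\phi)\in\mathcal K$, define $U$ and $\omega$ by \eqref{coef}. Define $g,c_0,c_1$ by \eqref{data}, with $w=\tilde\phi_{zz}$ and $u=c_1+\int_0^zJ\tilde\phi_{zz}\,dz$.

The function $c_1$ is bounded in $\cH^{n+2}$. The function $c_0/\delta$ is the sum of a bounded element of $\cH^{n+2}$ and of $(3B_0-B_0^3)/6$. The latter has derivative in $L^1\cap H^\infty$, so it lies in $\dot H^{5/8}$. Also $B'$ is bounded in $H^{n+1}$. With \eqref{com2} and \eqref{Y1}--\eqref{Y4} we obtain
\[
\|(g,c_0,0)\|_\cY+\|Dg\|\lesssim\delta(1+C_0),\qquad\cN\lesssim1,
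\]
with constants independent of $C_0$ and $C_1$. Let $(\phi,p)$ be given by Proposition \ref{prop.lin}. If $C_0$ is large enough, then $\|\phi\|_*\le C_0$. Moreover
\begin{equation}\label{pr}
p=2\kappa D^{\frac12}c_1+\delta r,\qquad\|r\|_{\dot H^{-1/8}\cap H^n}\lesssim1+C_0 .
\end{equation}
In particular $\p_+^{-1/2}r\in\cH^{n+1/2}$. Using Lemma \ref{lem.inv}, set
\begin{equation}\label{bnew}
b^{\rm new}=\cL^{-1}\big(b^2-\kappa^{-1}\delta\,\p_+^{-1/2}r\big).
\end{equation}
Its norm is at most $C(C_1^2\delta^2+(1+C_0)\delta)\le C_1\delta$, for $C_1$ large and then $\delta$ small. Thus $(b,\tilde\phi)\mapsto(b^{\rm new},\phi)$ maps $\mathcal K$ into itself.

This map is weakly continuous. Indeed, along a weakly convergent sequence in $\mathcal K$, the functions $B$, $B'$, $\tilde\phi_{zz}$, $U$ and $g$ are locally equicontinuous, so they converge locally uniformly. Any weak limit of the corresponding $\phi$ therefore solves the limiting problem \eqref{lin}, whose solution is unique. Then $r$ and $b^{\rm new}$ converge weakly as well. The Schauder--Tychonoff theorem gives a fixed point.

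At the fixed point, $w=\p_y^2\Phi$ and $u=\p_y\Phi$, and \eqref{coef} becomes $U=\frac12(Y^2-\delta^2)+\delta^2u$. So $\Phi$ solves \eqref{red}--\eqref{data} with $\p_x\Phi$ replaced by $D\Phi$.

\medskip
\emph{The limit $N\to\infty$.} All the bounds above are uniform in $N$. Along a subsequence, $b$ and $r$ converge weakly, and $u$, $w$ and $\Phi=c_0+\int_0^zJu\,dz$ converge locally uniformly. Furthermore $w_z$ converges weakly in $H^1_zH^n_x$, and $D\Phi$ converges weakly in $H^2_zH^n_x$, necessarily to $\p_x\Phi$. The limit solves \eqref{red}--\eqref{data}. From \eqref{pr}, \eqref{bnew} and the equation for $B_0$ we get
\[
p=\kappa\,\p_+^{1/2}(1-B^2)+\delta r,\qquad\cA(B-f)=B^2-1-\kappa^{-1}\delta\,\p_+^{-1/2}r .
\]
Applying $-\kappa\p_+^{1/2}$ to the second identity gives $p=\kappa\p_x\Lambda(B-f)$, which is \eqref{law2}. Estimate \eqref{Y2} passes to the limit. It gives $|u|\lesssim z^{-3/20}$ for $z\ge2$, which proves \eqref{far}.

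The derivatives $\p_x^i\p_z^j\psi$ are continuous for $j\le3$ and $i\le n-1$. The momentum equation gives each further normal derivative at the cost of at most one tangential derivative. So the solution is $C^l$ if $n$ is large.

In the scaled variables,
\[
\p_yU=y+\delta B+\delta^2w,\qquad\p_y^2U=1+\delta^2\p_yw .
\]
Here $w$, $\p_xw$ and $\p_yw$ are bounded, and $\|B-B_0\|_{C^1}\lesssim\delta$. By \eqref{Y2}, $w(x,z)\to0$ as $|x|\to\infty$ for every $z$, and also $b\to0$. Undoing the scaling gives the estimates and limits in the theorem. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec.model}

It remains to produce regular solutions of \eqref{model}. Since $\operatorname{Re}(\pm i\xi)^{3/2}\le0$, the operator $\cA-2:H^{3/2}\to L^2$ is invertible, and its inverse has norm at most $\frac12$ on $L^2$.

\subsection{A front}

\begin{proposition}\label{prop.front}
The equation $\p_+^{3/2}B=B^2-1$ has a regular solution with $B_0(-\infty)=1$ and $B_0(+\infty)=-1$. The first zero of $B_0$ is simple.
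\end{proposition}

\begin{proof}
\emph{Existence.} With $\eta=1-B$ the equation is $\p_+^{3/2}\eta=2\eta-\eta^2$. Let $\nu=2^{2/3}$. The series $\eta=\sum_{j\ge1}a_je^{j\nu x}$, with
\[
a_1=1,\qquad2(j^{3/2}-1)a_j=-\sum_{i=1}^{j-1}a_ia_{j-i},
\]
is a solution near $-\infty$, because the $|a_j|$ are bounded by the Catalan numbers. We continue it by the Volterra equation
\begin{equation}\label{volt}
\eta(x)=\frac1{\Gamma(3/2)}\int_{-\infty}^x(x-t)^{\frac12}(2\eta-\eta^2)(t)\,dt .
\end{equation}
The solution is smooth, and it exists as long as it stays bounded.

Let $v=\eta'$ and $v_x=v\mathbf 1_{(-\infty,x)}$. Multiply $\p_+^{1/2}v=2\eta-\eta^2$ by $v$ and integrate up to $x$. Since $\p_+^{1/2}$ depends only on the past, Plancherel's theorem gives
\begin{equation}\label{energy}
\eta(x)^2-\tfrac13\eta(x)^3=\tfrac1{\sqrt2}\|v_x\|_{\dot H^{1/4}}^2>0 .
\end{equation}
Hence $0<\eta<3$, the solution is global, and $v\in\dot H^{1/4}\subset L^4$. The function $2\eta-\eta^2=\p_+^{1/2}v$ is then uniformly continuous and belongs to $\dot H^{-1/4}$, so it tends to $0$ at $+\infty$. Thus $\eta$ tends to $0$ or to $2$. The first case is excluded by \eqref{energy}, because $\liminf_{x\to\infty}\|v_x\|_{\dot H^{1/4}}\ge\|v\|_{\dot H^{1/4}}>0$.

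Differentiating \eqref{volt} expresses $v(x)$ as the integral of $(2-2\eta)v$ over $(-\infty,x)$ against a positive kernel. So $v>0$ up to and including the first point where $\eta=1$. The first zero of $B_0=1-\eta$ is therefore simple.

\emph{Decay.} The function $(2+\lambda^{3/2})^{-1}$ is holomorphic and bounded in $\operatorname{Re}\lambda>0$. Its restriction to the imaginary axis lies in $H^1\cap L^1$. Hence $(\p_+^{3/2}+2)^{-1}$ is convolution with a kernel $\mathcal G\in L^1\cap L^\infty$ supported in $[0,\infty)$. By the Laplace transform, $\eta=\mathcal G*(4\eta-\eta^2)$.

Let $\bar\eta$ be smooth, equal to $0$ near $-\infty$ and to $2$ near $+\infty$. Then $\rho=\eta-\bar\eta$ satisfies
\begin{equation}\label{rho}
\rho=\mathcal G*\big(2\bar\eta-\bar\eta^2+(4-2\bar\eta)\rho-\rho^2\big)+(2\mathcal G*\bar\eta-\bar\eta).
\end{equation}
The last term is in $H^\infty$, as its Fourier transform shows. The first bracket decays exponentially at $-\infty$ and equals $-\rho^2$ near $+\infty$. So for large $R$,
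\[
\rho+\mathcal G*\big((\mathbf 1_{x>R}\,\rho)\,\rho\big)\in L^2\cap L^\infty,\qquad\|\mathcal G\|_{L^1}\sup_{x>R}|\rho|<1 .
\]
Regard this as a linear equation for $\rho$. Its Neumann series converges in both $L^\infty$ and $L^2$, so $\rho\in L^2$. Iterating \eqref{rho} gives $\rho\in H^\infty$.

\emph{Surjectivity.} Let $h\in L^2$. Let $Q=B_0$ for $x<-R$ and $Q=1$ otherwise. For large $R$ the operator $\p_+^{3/2}-2Q$ is invertible. After subtracting $\cL(\p_+^{3/2}-2Q)^{-1}h$, we may assume that $h$ is supported in $[-R,\infty)$. It then suffices to find $b\in L^2$ supported in $[-R,\infty)$ with
\[
b=\mathcal G*\big(h+2(B_0+1)b\big).
\]
This Volterra equation is solvable on every interval $[-R,R']$. For large $R'$ it is solvable in $L^2(R',\infty)$ by a Neumann series, since $B_0+1\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For the supersonic law, apply Theorem \ref{thm3} with $f=0$ to $B_0$. Reflection in $x$ exchanges $\p_+^{3/2}$ and $\p_-^{3/2}$, so for the subsonic law apply it to $B_0(-x)$. The assertions about the zeros follow from the $C^1$ estimate of the wall shear.
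\end{proof}

\subsection{Multiple solutions}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $\cA=\p_-^{3/2}$, that is,
\[
\cA v(x)=\frac1{\Gamma(-3/2)}\int_0^\infty\big(v(x+t)-v(x)-tv'(x)\big)\frac{dt}{t^{5/2}},\qquad\Gamma(-3/2)>0 .
\]

\emph{Two solutions.} Let $h\in C_c^\infty$ be nonnegative and nonzero, and let $v=(2-\cA)^{-1}h\in H^\infty$. Evaluating the equation at a negative minimum shows that $v\ge0$. The symbol of $(2-\cA)^{-1}$ is integrable and has positive real part, so its kernel is continuous and positive at $0$. Taking the support of $h$ small, we get $v>0$ on it. For $K\in\R$ put
\[
B^K=1-\frac h{2v}+Kv,
\]
with $h/v=0$ off the support of $h$. Then
\[
(B^K)^2-(B^{-K})^2=2K(2v-h)=\cA(B^K-B^{-K}).
\]
Hence $B^K$ and $B^{-K}$ solve the same equation
\begin{equation}\label{forced}
\cA B-(B^2-1)=e,\qquad e\in H^\infty .
\end{equation}
For large $K$ we have $\inf B^K>0$ and $\inf B^{-K}<0$. The operator $\cA-2B^K$ is a compact perturbation of $\cA-2$. It is injective when $\inf B^K>0$, because the real part of its quadratic form is then negative. By the analytic Fredholm theorem it is invertible for all $K$ outside a discrete set. Fix a large $K$ such that it is invertible for both $K$ and $-K$.

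\emph{Superposition.} For $\sigma\in\{\pm1\}^k$ and large $R$ put
\[
b_j=B^{\sigma_jK}(\cdot-jR)-1,\qquad B_\sigma=1+\sum_{j=1}^kb_j,\qquad e_R=\sum_{j=1}^ke(\cdot-jR).
\]
Then $B_\sigma$ solves \eqref{forced} with right side $e_R+o(1)$ in $L^2$ as $R\to\infty$. Its linearization is
\[
\Big(1-\sum_j\mathcal C_j\Big)(\cA-2),\qquad\mathcal C_j=2b_j(\cA-2)^{-1}.
\]
Each $\mathcal C_j$ is a translate of one of two fixed compact operators, so $\|\mathcal C_i\mathcal C_j\|\to0$ for $i\ne j$. Therefore $1-\sum_j\mathcal C_j=\prod_j(1-\mathcal C_j)+o(1)$ is invertible, uniformly in large $R$.

The set $\cA(C_c^\infty)$ is dense in $L^2$. So we can choose $R$ large and then $f\in C_c^\infty$ with $\cA f$ as close to $e_R$ as we wish. The contraction principle gives, for each $\sigma$, a solution of \eqref{model} as close as we wish to $B_\sigma$ in $H^{3/2}\subset L^\infty$, with invertible linearization. It lies in $1+H^\infty$ by elliptic regularity, and so it is regular.

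These $2^k$ solutions have different sign patterns. The one with $\sigma=(1,\dots,1)$ has positive infimum, and each of the others is negative somewhere. Apply Theorem \ref{thm3} to each of them. Since $\p_y^2U\ge\frac12$, reversed flow occurs exactly above the points of negative wall shear, and only up to a bounded height. These points form a bounded set, because the wall shear tends to $\tau$ at both ends.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Br} Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles, Nonlinearity 12 (1999).
\bibitem{BS} S. N. Brown, K. Stewartson, On an integral equation of marginal separation, SIAM J. Appl. Math. 43 (1983).
\bibitem{CM} D. Catherall, K. W. Mangler, The integration of the two-dimensional laminar boundary-layer equations past the point of vanishing skin friction, J. Fluid Mech. 26 (1966).
\bibitem{DMR} A.-L. Dalibard, F. Marbach, J. Rax, Linear and nonlinear parabolic forward-backward problems, arXiv:2203.11067.
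\bibitem{DM} A.-L. Dalibard, N. Masmoudi, Separation for the stationary Prandtl equation, Publ. Math. IH\'ES 130 (2019).
\bibitem{DWWZ} M. Dong, C. Wang, Q. Wu, Z. Zhang, On the classical solution for the steady triple-deck equations, arXiv:2508.12965.
\bibitem{DGIM} K. G. Duong, T.-E. Ghoul, S. Iyer, Y. Maekawa, Boundary-layer separation beyond the square-root law, arXiv:2610.01689.
\bibitem{ES} J. W. Elliott, F. T. Smith, Dynamic stall due to unsteady marginal separation, J. Fluid Mech. 179 (1987).
\bibitem{GVIM} D. G\'erard-Varet, S. Iyer, Y. Maekawa, Improved well-posedness for the Triple-Deck and related models via concavity, arXiv:2205.15829.
\bibitem{Go} S. Goldstein, On laminar boundary-layer flow near a position of separation, Quart. J. Mech. Appl. Math. 1 (1948).
\bibitem{GI} Y. Guo, S. Iyer, Validity of steady Prandtl layer expansions, Comm. Pure Appl. Math. 76 (2023).
\bibitem{IM} S. Iyer, Y. Maekawa, Local rigidity of the Couette flow for the stationary Triple-Deck equations, arXiv:2405.10532.
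\bibitem{IMas} S. Iyer, N. Masmoudi, Reversal in the stationary Prandtl equations, arXiv:2203.02845.
\bibitem{Li} M. J. Lighthill, On boundary layers and upstream influence II, Proc. Roy. Soc. A 217 (1953).
\bibitem{MW} N. Masmoudi, T. K. Wong, On the $H^s$ theory of hydrostatic Euler equations, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{Me} R. E. Meyer, A view of the triple deck, SIAM J. Appl. Math. 43 (1983).
\bibitem{Ne} V. Ya. Neiland, Theory of laminar boundary layer separation in supersonic flow, Fluid Dynamics 4 (1969).
\bibitem{Ru} A. I. Ruban, Asymptotic theory of short separation regions on the leading edge of a slender airfoil, Fluid Dynamics 17 (1982).
\bibitem{SWZ} W. Shen, Y. Wang, Z. Zhang, Boundary layer separation and local behavior for the steady Prandtl equation, arXiv:1904.08055.
\bibitem{St} K. Stewartson, Is the singularity at separation removable?, J. Fluid Mech. 44 (1970).
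\bibitem{SSK} K. Stewartson, F. T. Smith, K. Kaups, Marginal separation, Stud. Appl. Math. 67 (1982).
\bibitem{SW} K. Stewartson, P. G. Williams, Self-induced separation, Proc. Roy. Soc. A 312 (1969).
\end{thebibliography}

\end{document}
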